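\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakp}{\mathfrak{p}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bor}{Bor}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\uPGL}{\mathbf{PGL}}

\newtheorem{mainthm}{Theorem}
\newtheorem{mainlm}[mainthm]{Lemma}
\theoremstyle{definition}
\newtheorem{mainex}[mainthm]{Example}
\newtheorem{mainrm}[mainthm]{Remark}

\title[Quasi-Split Groups over Ramified Regular Local Rings]
{The Grothendieck--Serre Conjecture for Quasi-Split Groups over Ramified Regular Local Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a regular local ring with $6\in R^\times$, possibly ramified, and let $G$ be a
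reductive $R$-group scheme whose generic fiber is quasi-split. We show that $G$ is quasi-split
and that every generically trivial $G$-torsor is trivial, provided that $G$ has no factor of
type $E_8$ or that $\dim R\leq 6$. In particular, the Grothendieck--Serre conjecture holds over
all such rings for quasi-split groups of types $G_2$, $F_4$, $E_6$, $E_7$ and trialitarian $D_4$,
and up to dimension six for all quasi-split groups.
\end{abstract}

\maketitle

Let $R$ be a regular local ring with maximal ideal $\frakm$ and fraction field $K$, and let $G$ be
a reductive $R$-group scheme (with connected fibers). A $G$-torsor over $R$ is \emph{generically
trivial} if it has a $K$-point, and the Grothendieck--Serre conjecture predicts that such a torsor
has an $R$-point. We call a reductive group scheme over a semilocal ring \emph{quasi-split} if it
has a Borel subgroup. A companion conjecture, going back to Colliot-Th\'el\`ene \cite{CT79} and
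Panin \cite{Pan09}, predicts among other things that $G$ is quasi-split as soon as $G_K$ is.

The model for both statements is the theorem of Auslander and Goldman \cite[Thm.~7.2]{AG60},
which implies that an Azumaya $R$-algebra split by $K$ is a matrix algebra. In \cite{Fir22}, First
combined that theorem with generic objects over smooth $\Z$-algebras in order to carry Kneser's
splitting criterion for algebras with orthogonal involution from fields to all rings. Here we use
the same generic objects to prove the analogue of the Auslander--Goldman theorem for other
quasi-split groups.

Recall that $R$ is \emph{ramified} if it has mixed characteristic $(0,p)$ and $p\in\frakm^2$.
For unramified $R$, the Grothendieck--Serre conjecture is now a theorem. It is due to Fedorov and
Panin \cite{FP15,Pan20} when $R$ contains a field, to \v{C}esnavi\v{c}ius \cite{Ces22} when $G$ is
quasi-split, and to Liu \cite{Liu26} in general. These proofs fiber $\Spec R$ into smooth curves,
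which is impossible for a general ramified $R$. Over ramified rings, the conjecture is known when
$R$ is henselian or $\dim R\leq 1$ (see the history in \cite{Liu26}), for quasi-split groups when
$\dim R=2$ by work of Nisnevich \cite{Nis89} and Guo \cite{Guo26}, and for particular groups, such as
tori \cite{CTS87} and $\uPGL_n$. Very recently, Tursunbaev \cite{Tur26} settled both conjectures for
quadratic forms when $2\in R^\times$. We are not aware of a result in the literature for groups of type
$F_4$, $E_6$, $E_7$ or $E_8$ over general ramified rings of dimension at least three.
We prove:

\begin{mainthm}\label{TH:main}
Let $R$ be a regular local ring with $6\in R^\times$ and fraction field $K$, and let $G$ be a
reductive $R$-group scheme such that $G_K$ is quasi-split. If the root system of $G$ has a component
of type $E_8$, assume that $\dim R\leq 6$. Then:
\begin{enumerate}
\item[\rm(a)] $G$ is quasi-split.
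\item[\rm(b)] Every generically trivial $G$-torsor over $R$ is trivial.
\end{enumerate}
\end{mainthm}

The proof makes no attempt to fiber $\Spec R$. We first show that $G$ acquires Borel subgroups over
finite \'etale covers whose degrees have no common factor prime to the residue characteristic
(Theorem~\ref{TH:covers}). This step is Tursunbaev's argument \cite[\S\S2--4]{Tur26}, which develops an
idea of Panin and Pimenov \cite{PP10}, run at an arbitrary invertible prime rather than at $2$.
Unlike a Borel subgroup of $G_K$, the covers and their Borel subgroups can always be spread out to a
smooth $\Z$-algebra. Over the fraction field of that algebra we can use the known cases of Serre's
question on zero-cycles of degree one, and \v{C}esnavi\v{c}ius's theorem brings us back to $R$
(Theorem~\ref{TH:coprime}). The plan of passing through covers of coprime degrees is Panin's
\cite{Pan09}; Panin and Petrov \cite{PPe15} applied it to some exceptional groups in equal characteristic.

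Serre's question is open for $E_8$, so this type needs a different argument. We show that over any
noetherian semilocal ring of dimension at most $6$, regular or not, an $E_8$-torsor which is trivial
over all residue fields reduces to a parabolic subgroup of type $E_7$ (Theorem~\ref{TH:E8}).

Theorem~\ref{TH:main} falls short of the full conjectures. It says nothing about residue
characteristics $2$ and $3$, about $E_8$ in dimension greater than $6$, or about groups which are not
generically quasi-split.

\begin{mainrm}
If $30\in R^\times$, then the bound on $\dim R$ is needed only because of an open problem about fields.
Namely, suppose that in characteristic $0$, every torsor under the split group of type $E_8$ which has a
zero-cycle of degree one is trivial. Then the proof of Theorem~\ref{TH:coprime} allows
factors of type $E_8$ once $6$ is replaced by $30$, and Theorem~\ref{TH:main} follows in every dimension.
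\end{mainrm}

\section*{Proof of Theorem~\ref{TH:main}}

Rings are commutative. An \emph{\'etale cover} of a ring is a finite \'etale algebra of constant positive
rank, called its degree. We write $\Bor(G)$ for the scheme of Borel subgroups of a reductive group
scheme $G$. It is smooth and projective with geometrically connected fibers, and it depends only on the
adjoint group of $G$ \cite[XXII, 5.8.3]{SGA3}. Weil restriction is denoted by $\Res$.

We begin with a standard fact.

\begin{mainlm}\label{LM:torsor}
Let $G$ be an adjoint semisimple group scheme over a semilocal ring $A$. There are a quasi-split adjoint
$A$-group scheme $G^{\mathrm q}$ and a $G^{\mathrm q}$-torsor $E$ with $G\cong\Aut(E)$. For any semilocal
$A$-algebra $A'$, the group $G_{A'}$ is quasi-split if and only if $E(A')\neq\emptyset$.
\end{mainlm}

\begin{proof}
The first assertion is \cite[XXIV, 3.11]{SGA3}. Let $T\subseteq B$ be a maximal torus and a Borel subgroup of
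$G^{\mathrm q}$. Then $\Bor(G)\cong E/B$, so $G_{A'}$ is quasi-split if and only if $E_{A'}$ is induced from a
$B$-torsor. Now $\HH^1(A',B)=\HH^1(A',T)$ by \cite[XXVI, 2.3]{SGA3}. Since $G^{\mathrm q}$ is adjoint, $T$ is the Weil
restriction of $\mathbb{G}_m$ from a finite \'etale $A$-algebra \cite[XXIV, 3.13]{SGA3}. Thus $\HH^1(A',T)$ is the
Picard group of a semilocal ring, which is trivial.
\end{proof}

The next theorem involves no regularity assumption. It rests on the following four results.
\begin{enumerate}
\item[(F)] (First \cite[Thm.~3]{Fir22}.) Let $H$ be a linear $\Z$-group scheme which is an extension of a finite
locally free group scheme by a reductive one. Every $H$-torsor over an affine scheme is pulled back from an
$H$-torsor over a smooth $\Z$-scheme.
\item[(B)] (Black \cite{Bla11}, relying in the exceptional types on the triviality of the kernel of the Rost invariant;
see \cite{Gar01}.) Let $H$ be a quasi-split adjoint semisimple group without factors of type $E_8$ over a field of
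characteristic not $2$. An $H$-torsor with a zero-cycle of degree one is trivial.
\item[(T)] (Tits \cite{Tit92}; see also \cite[\S2]{Ser95}.) An absolutely simple group over a field, of type other
than $A_n$ and $E_8$, splits over an extension of degree $2^a3^b$ for some $a,b\geq 0$. For $E_8$ the same holds with
$2^a3^b5^c$.
\item[(\v{C})] (\v{C}esnavi\v{c}ius \cite[Thm.~9.1]{Ces22}.) Over an unramified regular local ring, a generically
trivial torsor under a quasi-split reductive group scheme is trivial.
\end{enumerate}

\begin{mainthm}\label{TH:coprime}
Let $R$ be a local ring and let $G$ be an adjoint semisimple $R$-group scheme without factors of type $E_8$.
Let $R_1,\dots,R_m$ be \'etale covers of $R$ over which $G$ becomes quasi-split, and let $\delta$ be the greatest common
divisor of their degrees. Suppose that $\delta=1$, or that $\delta$ is prime to $6$ and $G$ has no factors of type $A$.
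Then $G$ is quasi-split.
\end{mainthm}

\begin{proof}
Let $n_i$ be the degree of $R_i$ and let $G_0$ be the split $\Z$-form of $G$. The tuple $(G,R_1,\dots,R_m)$ corresponds to a torsor
under
\[
H=\Aut(G_0)\times \mathfrak{S}_{n_1}\times\dots\times \mathfrak{S}_{n_m}.
\]
This group is an extension of a finite constant group by $G_0$, and it is linear because it is affine, flat and of finite
type over $\Z$. By (F), our tuple is the pullback, along some morphism $\Spec R\to S$, of a similar tuple
$(\mathcal{G},S_1,\dots,S_m)$ over a smooth $\Z$-scheme $S$. Form the fiber product over $S$
\[
S'=\prod_{i=1}^m\Res_{S_i/S}\bigl(\Bor(\mathcal{G})_{S_i}\bigr).
\]
It is a smooth $S$-scheme \cite[\S7.6]{BLR90}, hence smooth over $\Z$. A choice of Borel subgroups of the groups $G_{R_i}$
lifts $\Spec R\to S$ to $S'$. Let $A$ be the local ring of $S'$ at the image of the closed point. Then $A$ is an unramified
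regular local ring whose fraction field $F$ has characteristic $0$. Moreover, $G$ is a base change of $\mathcal{G}_A$, and
$\mathcal{G}_A$ becomes quasi-split over \'etale covers of $A$ of degrees $n_1,\dots,n_m$.

Let $E$ be the torsor that Lemma~\ref{LM:torsor} attaches to $\mathcal{G}_A$, and let $\iota$ be the greatest common divisor
of the degrees of the closed points of $E_F$. Since $E_F$ has a point in an \'etale $F$-algebra of dimension $n_i$ for each
$i$, we have $\iota\mid\delta$. We claim that $\iota=1$. If not, let $q$ be a prime factor of $\iota$. By assumption, $q\geq 5$ and
$\mathcal{G}_F$ has no factors of type $A$. Let $F_q$ be the fixed field of a Sylow pro-$q$ subgroup of the absolute Galois group
of $F$. The group $\mathcal{G}_{F_q}$ is a product of Weil restrictions of absolutely simple groups over finite extensions of $F_q$.
All finite extensions of these fields have $q$-power degree, so the absolutely simple groups are split by (T).
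Therefore $\mathcal{G}_{F_q}$ is quasi-split and $E(F_q)\neq\emptyset$. This gives a closed point of $E_F$ of degree prime to $q$,
a contradiction.

Now (B) shows that $E_F$ is trivial, and (\v{C}) shows that $E$ is trivial. Hence $\mathcal{G}_A$ is quasi-split, and so is $G$.
\end{proof}

We now produce the covers. For quadrics and $\ell=2$, the following theorem and its proof are due to Tursunbaev \cite{Tur26}.

\begin{mainthm}\label{TH:covers}
Let $R$ be a regular local ring whose fraction field $K$ has characteristic $0$, and let $\ell$ be a prime which is invertible
in $R$. Let $X$ be a smooth projective $R$-scheme with geometrically connected fibers. If $X(K)\neq\emptyset$, then
$X(R')\neq\emptyset$ for some \'etale cover $R'$ of $R$ of degree prime to $\ell$.
\end{mainthm}

\begin{proof}
There is a nonzero $h\in R$ with $X(R[h^{-1}])\neq\emptyset$. By Popescu's theorem \cite{Pop19}, $R$ is a filtered colimit of
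regular local rings essentially of finite type over $\Z$. The scheme $X$, the elements $h$ and $\ell^{-1}$, and the point over
$R[h^{-1}]$ descend to one of these rings. We may therefore assume that $R$ is a local ring of an integral affine scheme $U$,
flat and of finite type over $\Z[\ell^{-1}]$, and that $X$ extends to a projective $U$-scheme. Let $\Gamma$ be the closure of the
$K$-point in this extension. By Gabber's theorem \cite[Thm.~2.4]{IT14}, there is a regular integral scheme with a projective,
surjective and generically finite morphism to $\Gamma$ whose degree is prime to $\ell$.

For a finite set of variables $T$, let $R(T)$ be the localization of $R[T]$ at $\frakm R[T]$. It is a regular local ring, and
$R(T)(T')=R(T\sqcup T')$. Call an $R(T)$-scheme \emph{admissible} if it is regular, integral and projective, it admits an
$R(T)$-morphism to $X_{R(T)}$, and its generic fiber is finite of degree prime to $\ell$. Localizing the scheme given by Gabber's
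theorem, we get an admissible scheme with $T=\emptyset$.

Let $Y$ be admissible over $A=R(T)$. Write $k$ for the residue field of $A$, $n$ for the degree of the generic fiber of $Y$, and put
$t=\dim Y_k$. We construct an admissible $Y'$ over some $A(T')$ whose closed fiber has dimension at most $\max\{0,t-1\}$, and which is
finite \'etale if $t=0$.

Embed $Y$ as a closed subscheme of $M=X_A\times_A\bbP^N_A$ with $N\geq 2$, and let $c$ be the relative dimension of $M$. Both schemes are
regular, so the embedding is regular, and its codimension is $c$, as one sees on the generic fiber. The blow-up $\widetilde M$ of $M$ along
$Y$ is regular and integral, and its exceptional divisor $D$ is a $\bbP^{c-1}$-bundle over $Y$. Consequently,
\begin{equation}\label{EQ:dim}
\dim D_k=t+c-1,\qquad \dim\widetilde M_k\leq\max\{c,\,t+c-1\}.
\end{equation}
Let $L$ be a very ample line bundle on $M$. If $m$ is a large multiple of $\ell$, then $L^{\otimes m}(-D)$ defines a closed embedding
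$\widetilde M\subseteq\bbP^w_A$. Let $T'$ be the set of coefficients of $c$ generic linear forms on $\bbP^w$, and let $Y'$ be their common zero
scheme in $\widetilde M_{A(T')}$.

The zero scheme of these forms in $\widetilde M_{A[T']}$ is a vector bundle over $\widetilde M$. Thus $Y'$ is regular, and it is integral if nonempty.
The generic fiber of $\widetilde M$ is the blow-up of a smooth projective $c$-fold in a reduced finite subscheme of degree $n$. Hence the generic fiber
of $Y'$ is finite of degree
\[
m^c\,(L^c)-n,
\]
which is prime to $\ell$. So $Y'$ is admissible. Its closed fiber is the generic linear section of $\widetilde M_k$ of codimension $c$, and
\eqref{EQ:dim} gives the bound on its dimension. If $t=0$, this section misses $D_k$. It is then a generic linear section of the smooth variety
$M_k\smallsetminus Y_k$, hence smooth of dimension $0$ by Bertini's theorem. By the Jacobian criterion, $Y'$ is \'etale over $A(T')$ along its closed fiber.
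Being proper, it is finite \'etale.

Repeating the construction, we obtain an \'etale cover of some $R(T)$, of degree prime to $\ell$, over which $X$ has a point. The cover and the point
are defined over $R[T][f^{-1}]$ for some $f\notin\frakm R[T]$. There is an \'etale cover $R_0$ of $R$ of degree prime to $\ell$ with an $R$-algebra
homomorphism $R[T][f^{-1}]\to R_0$. Indeed, we take $R_0=R$ if $R/\frakm$ is infinite, and otherwise we lift a field extension of $R/\frakm$ of large degree prime
to $\ell$. Base change to $R_0$ gives the required $R'$.
\end{proof}

We turn to type $E_8$. Until the end of the proof of Theorem~\ref{TH:E8}, $H$ denotes the split $\Z$-group scheme of this type. Let $\Phi$ be its
root system, $\alpha_1,\dots,\alpha_8$ the simple roots in Bourbaki's numbering, and $\theta$ the highest root. Let $x_\beta$ be the root subgroups, and
let $e_\beta$ be the root vectors in a Chevalley basis of the Lie algebra $\frakg$. An element of $H(V)$, where $V$ is a ring, is \emph{elementary} if it is a
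product of elements $x_\beta(a)$ with $\beta\in\Phi$ and $a\in V$.

Let $P$ be the standard parabolic subgroup whose Levi subgroup has simple roots $\alpha_1,\dots,\alpha_7$, and so has type $E_7$. Put $X=H/P$ and let $o\in X(\Z)$ be
the base point. The group $P$ stabilizes the line spanned by $e_\theta$, so this line defines an $H$-equivariant line subbundle $\mathcal{L}$ of
$\frakg\otimes\mathcal{O}_X$.

The Weyl group is transitive on $\Phi$, and the stabilizer of $\theta$ is the Weyl group of $E_7$. The orbits on $X$ of the \emph{opposite} Borel subgroup $B^-$ are
therefore indexed by $\Phi$: if $\beta=w\theta$, we set $C_\beta=B^-wo$. Let $\lambda(\beta)$ be the codimension of $C_\beta$, which is the least length of such a $w$.
We use the following properties of the Bruhat decomposition, in which $\alpha$ is a simple root and points are taken in a field.
\begin{enumerate}
\item[(i)] If $\langle\beta,\alpha^\vee\rangle=0$, then $x_\alpha(a)$ preserves $C_\beta$.
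\item[(ii)] If $\langle\beta,\alpha^\vee\rangle>0$, then $\lambda(s_\alpha\beta)=\lambda(\beta)+1$ and $x_\alpha(a)$ preserves $C_\beta\cup C_{s_\alpha\beta}$.
If $a\neq 0$, then $x_\alpha(a)$ lies in $B^-s_\alpha B^-$ and maps $C_{s_\alpha\beta}$ into $C_\beta$.
\item[(iii)] At a point of $C_\beta$, a generator of $\mathcal{L}$ has nonzero $e_\beta$-coordinate. Its $e_\theta$-coordinate is zero unless $\beta=\theta$.
\end{enumerate}

The next lemma is a statement of the kind that underlies the surjective stability theorems of Stein \cite{Ste78} and Plotkin \cite{Plo93}. We prove the version we need by
moving a point into general position with respect to the cells.

\begin{mainlm}\label{LM:transitive}
Let $V$ be a noetherian ring with $\dim V\leq 5$, and let $x\in X(V)$ be such that $x^*\mathcal{L}$ is free. Then $x=\gamma o$ for some elementary $\gamma\in H(V)$.
\end{mainlm}

\begin{proof}
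We are free to replace $x$ by an elementary translate. For $\frakp\in\Spec V$, let $x(\frakp)\in X(\kappa(\frakp))$ be the value of $x$ at $\frakp$. For $\beta\in\Phi$, put
\[
f(\beta)=\lambda(\beta)+\sup\{\dim V/\frakp\,:\,x(\frakp)\in C_\beta\},
\]
where $\sup\emptyset=-\infty$. Note that $f(\theta)\leq 5$.

\emph{Step 1.} Fix a simple root $\alpha$. We claim that there is $a\in V$ such that the function $f'$ attached to $x_\alpha(a)x$ satisfies
\begin{equation}\label{EQ:move}
f'(\beta),\ f'(s_\alpha\beta)\ \leq\ \max\{f(\beta),\,f(s_\alpha\beta)-1\}
\qquad\text{whenever }\langle\beta,\alpha^\vee\rangle>0.
\end{equation}
By (i), we have $f'(\beta)=f(\beta)$ for every $a$ when $\langle\beta,\alpha^\vee\rangle=0$.

For $\langle\beta,\alpha^\vee\rangle>0$, let $Z_\beta$ be the set of primes $\frakp$ with $x(\frakp)\in C_\beta\cup C_{s_\alpha\beta}$. These sets are pairwise disjoint and constructible,
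and by (ii) they do not change when we translate by $x_\alpha(V)$. Each has finitely many minimal elements. List all of these minimal elements as $\frakp_1,\dots,\frakp_r$, in such an order that
$\frakp_i\nsubseteq\frakp_j$ for $i<j$. We treat them in turn. If $\frakp_j\in Z_\beta$ and $x(\frakp_j)\in C_{s_\alpha\beta}$, we choose
$a_j\in\bigcap_{i<j}\frakp_i$ with $a_j\notin\frakp_j$ and translate by $x_\alpha(a_j)$. By (ii), this moves $x(\frakp_j)$ into $C_\beta$, and it does not change $x(\frakp_i)$ for $i<j$.

Let $d$ be the supremum of $\dim V/\frakp$ over $Z_\beta$. The right-hand side of \eqref{EQ:move} equals $\lambda(\beta)+d$. At the end of the process, a prime that maps into $C_{s_\alpha\beta}$ is not
minimal in $Z_\beta$, so it has $\dim V/\frakp\leq d-1$. Both inequalities in \eqref{EQ:move} follow.

\emph{Step 2.} We arrange that $f(\beta)\leq 5$ for all $\beta$. Suppose that $\mu=\max f>5$, and let $\Sigma=f^{-1}(\mu)$. Choose $\beta'\in\Sigma$ with $\lambda(\beta')$ minimal.
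Since $\beta'\neq\theta$ and $\theta$ is the only dominant root, there is a simple root $\alpha$ with $\langle\beta',\alpha^\vee\rangle<0$. Apply Step~1 to $\alpha$. Then $\max f'\leq\mu$.
Put $\Sigma'=f'^{-1}(\mu)$. We have $\lambda(s_\alpha\beta')<\lambda(\beta')$, so $s_\alpha\beta'\notin\Sigma$, and \eqref{EQ:move} gives $\beta'\notin\Sigma'$. By \eqref{EQ:move} again, any element of
$\Sigma'\smallsetminus\Sigma$ is of the form $s_\alpha\beta$ with $\beta\in\Sigma$ and $\langle\beta,\alpha^\vee\rangle>0$, so its $\lambda$-value exceeds $\lambda(\beta')$. Thus we have removed from $\Sigma$ an element of least
$\lambda$-value, and have added only elements of larger $\lambda$-value. As $\Phi$ is finite, $\Sigma$ becomes empty after finitely many such moves, and $\max f$ drops. We continue until $\max f\leq 5$.

\emph{Step 3.} Every $x(\frakp)$ now lies in a cell $C_\beta$ with $\lambda(\beta)\leq 5$. Define
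\begin{gather*}
\beta_0=\theta,\qquad \beta_1=\beta_0-\alpha_8,\qquad \beta_2=\beta_1-\alpha_7,\qquad \beta_3=\beta_2-\alpha_6,\\
\beta_4=\beta_3-\alpha_5,\qquad \beta_5=\beta_4-\alpha_4,\qquad \beta_6=\beta_5-\alpha_3.
\end{gather*}
The root $\theta$ is the fundamental weight dual to $\alpha_8$. It follows that for $0\leq i\leq 4$, the only simple root pairing positively with $\beta_i$ is $\beta_i-\beta_{i+1}$.
Hence the roots with $\lambda\leq 5$ are exactly $\beta_0,\dots,\beta_5$.

Let $v\in\frakg\otimes V$ generate $x^*\mathcal{L}$, and let $v_i$ be its $e_{\beta_i}$-coordinate. By (iii), $v_0,\dots,v_5$ generate the unit ideal. For distinct $i,j\in\{0,\dots,6\}$ we have
$\langle\beta_i,\beta_j^\vee\rangle=1$. So $\beta_i-\beta_j$ is a root, and $x_{\beta_i-\beta_j}(a)$ adds $\pm av_j$ to $v_i$ and leaves the rest of $v_0,\dots,v_6$ unchanged. With these operations we first make $v_6=1$ and
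then $v_0=1$. By (iii), $x$ now factors through the open cell $C_\theta$. The unipotent radical of the parabolic subgroup opposite to $P$ maps isomorphically onto $C_\theta$ by $u\mapsto uo$, and its $V$-points are
elementary. The lemma follows.
\end{proof}

We combine the lemma with formal patching, which is also the tool used in dimension two in \cite{Nis89,Guo26}. The induction passes through singular rings, so it matters that they are allowed in the statement.

\begin{mainthm}\label{TH:E8}
Let $A$ be a noetherian semilocal ring with $\dim A\leq 6$, and let $E$ be an $H$-torsor over $A$ such that $E(\kappa(\frakp))\neq\emptyset$ for all $\frakp\in\Spec A$. Then $(E/P)(A)\neq\emptyset$.
\end{mainthm}

\begin{proof}
We argue by induction on $\dim A$. If $A$ is artinian, then $E(A)\neq\emptyset$ because $E$ is smooth. In general, after splitting off an artinian factor, we may assume that no minimal prime of $A$ is maximal.
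By the artinian case, $E$ is trivial over the local rings at the minimal primes, hence over a dense open subscheme of $\Spec A$. By prime avoidance, there is an element $h$ of the Jacobson radical, lying in no minimal prime,
such that $E$ is trivial over $A[h^{-1}]$. Fix a trivialization. Over $A[h^{-1}]$, it identifies $E/P$ with $X$ and $\Aut(E)$ with $H$.

Let $\widehat A$ be the $h$-adic completion of $A$ and put $V=\widehat A[h^{-1}]$. The ring $\widehat A$ is noetherian and semilocal, it has the same dimension as $A$, and all its maximal ideals contain $h$. Therefore $\dim V\leq 5$.
By induction, $E/P$ has a point over $A/hA$. Since $A/hA$ is semilocal and $E/P$ is projective, this point lies in an affine open subscheme, and by smoothness it lifts to a point $s\in(E/P)(\widehat A)$.

The equivariant line bundle $\mathcal{L}$ induces a line bundle on $E/P$, and its pullback along $s$ is free because $\widehat A$ is semilocal. So Lemma~\ref{LM:transitive} applies to $s_V\in X(V)$ and gives
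\[
s_V=\gamma o,\qquad\gamma=x_{\rho_1}(a_1)\cdots x_{\rho_n}(a_n),\qquad \rho_i\in\Phi,\quad a_i\in V.
\]
Consider the morphism $\varphi:\bbA^n_V\to\Aut(E)_V$ given by
\[
\varphi(b_1,\dots,b_n)=\gamma\cdot\bigl(x_{\rho_1}(a_1+b_1)\cdots x_{\rho_n}(a_n+b_n)\bigr)^{-1}.
\]
We use the dilation argument of Quillen \cite{Qui76}, in the form in which it appears in \cite[\S3]{Liu26}. Since $\varphi(0)=1$ and $\Aut(E)$ is affine, the pair $(1,\varphi)$ is a point of $\Aut(E)$ with values in
$\widehat A\times_VV[b_1,\dots,b_n]$. This ring is the colimit of the polynomial rings $\widehat A[c^{(N)}_1,\dots,c^{(N)}_n]$ along the maps $c_i^{(N)}\mapsto hc_i^{(N+1)}$, where $c_i^{(N)}$ corresponds to $h^{-N}b_i$.
As $\Aut(E)$ is finitely presented, our point comes from one of these rings. Thus there is $N$ such that $\varphi(h^Nc)$ extends to an element of $\Aut(E)(\widehat A)$ for every $c\in\widehat A^{\,n}$.

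Every element of $V$ is the sum of an element coming from $A[h^{-1}]$ and one coming from $h^N\widehat A$. We can therefore choose $c\in\widehat A^{\,n}$ such that each $a_i+h^Nc_i$ comes from $A[h^{-1}]$. This gives a factorization
$\gamma=\gamma_1\gamma_2$ over $V$, with $\gamma_1\in\Aut(E)(\widehat A)$ and $\gamma_2\in H(A[h^{-1}])$. The points
\[
\gamma_1^{-1}s\in(E/P)(\widehat A)\qquad\text{and}\qquad\gamma_2o\in(E/P)(A[h^{-1}])
\]
agree over $V$. Embed $E/P$ in some $\bbP^r_A$. By formal patching of modules \cite[Tag~05ES]{Stacks}, the two corresponding invertible quotients of the free module of rank $r+1$ glue to a quotient of $A^{r+1}$.
Since $\widehat A$ is faithfully flat over $A$, this quotient is invertible and the resulting $A$-point of $\bbP^r_A$ lies in $E/P$.
\end{proof}

It remains to put the pieces together.

\begin{proof}[Proof of Theorem~\ref{TH:main}]
(a) We may assume that $G$ is adjoint. If $R$ contains a field, then the assertion follows from Lemma~\ref{LM:torsor} and (\v{C}). So let $R$ have mixed characteristic $(0,p)$, where $p\geq 5$.
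By \cite[XXIV, 5.10]{SGA3}, $G$ is a product of groups $\Res_{R'/R}G'$, where $R'$ is a connected \'etale cover of $R$ and $G'$ has absolutely simple fibers. We may treat these factors separately, so assume that
$G=\Res_{R'/R}G'$. The ring $R'$ is a regular semilocal domain, and $G'$ is quasi-split over its fraction field.

Suppose first that $G'$ is not of type $E_8$. For each prime $\ell\neq p$, Theorem~\ref{TH:covers}, applied to $\Bor(G)$, gives an \'etale cover $R_\ell$ of degree prime to $\ell$ over which $G$ is quasi-split.
Take $R_2$, together with the covers $R_\ell$ for the primes $\ell\neq p$ dividing the degree of $R_2$. The greatest common divisor of their degrees is a power of $p$, hence prime to $6$.
If $G'$ is not of type $A$, then Theorem~\ref{TH:coprime} shows that $G$ is quasi-split.

If $G'$ is of type $A$, we need one more cover. Choose a connected Galois cover of $R$ splitting the Dynkin scheme of $G$, and let $R_p$ be the ring of invariants of a Sylow $p$-subgroup of its Galois group.
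The degree of $R_p$ is prime to $p$. Over $R_p$, the Galois action on the Dynkin diagram factors through a group of odd order, so the stabilizer of a connected component acts trivially on that component.
Hence $G_{R_p}$ is a product of Weil restrictions of groups $\uPGL_1(\mathcal{A})$, where each $\mathcal{A}$ is an Azumaya algebra over a regular semilocal domain and splits over its fraction field.
By \cite[Thm.~7.2]{AG60}, $\mathcal{A}$ is the endomorphism algebra of a projective module, and this module is free. Thus $G_{R_p}$ is quasi-split. After adding $R_p$ to our list, the degrees have greatest common divisor $1$,
and Theorem~\ref{TH:coprime} applies again.

We have now proved (a) for all groups without factors of type $E_8$. Suppose that $G'$ is of type $E_8$, so that $\dim R'\leq 6$. Write $G'=\Aut(E)$ for an $H$-torsor $E$ over $R'$. Let $\frakp\in\Spec R'$.
The proper scheme $\Bor(G')$ has a point over the fraction field of the regular local ring $R'_\frakp$. Applying the valuative criterion successively along a regular system of parameters, we find that it has a point over $\kappa(\frakp)$.
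So $E(\kappa(\frakp))\neq\emptyset$ by Lemma~\ref{LM:torsor}. By Theorem~\ref{TH:E8}, $G'$ has a parabolic subgroup $P'$ of type $E_7$. Let $L$ be the adjoint group of the quotient of $P'$ by its unipotent radical.
The generic fiber of $G'$ is split, hence so is that of $L$. By the case already treated, $\Res_{R'/R}L$ is quasi-split, which means that $L$ has a Borel subgroup. Its preimage in $P'$ is a Borel subgroup of $G'$, so $G$ is quasi-split.

(b) By (a), $G$ has a Borel subgroup $B$. Let $T$ be the quotient of $B$ by its unipotent radical, and let $E$ be a generically trivial $G$-torsor. The group $\Aut(E)$ has the same generic fiber as $G$, so it is quasi-split by (a).
Since $\Bor(\Aut(E))\cong E/B$, the torsor $E$ is induced from a $B$-torsor $E'$. The Borel subgroups of $G_K$ are conjugate under $G(K)$, so the map $\HH^1(K,B)\to\HH^1(K,G)$ has trivial kernel. Hence $E'$ is generically trivial, and so is
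the $T$-torsor that it induces. This $T$-torsor is trivial by the theorem of Colliot-Th\'el\`ene and Sansuc \cite[Thm.~4.1]{CTS87}. Finally, $\HH^1(R,B)\to\HH^1(R,T)$ is bijective \cite[XXVI, 2.3]{SGA3}, so $E'$ and $E$ are trivial.
\end{proof}

\begin{mainex}
Theorem~\ref{TH:main} places no restriction on the singularities of $R/pR$. Let $p\geq 5$ be a prime, let $f\in\Z[x_1,\dots,x_d]$ be nonzero modulo $p$ and have no terms of degree less than $2$, and let $R$ be the localization of
\[
\Z[x_1,\dots,x_d]/(p-f)
\]
at the ideal $(p,x_1,\dots,x_d)$. Then $R$ is a ramified regular local ring of dimension $d$, and $R/pR$ is the local ring of the hypersurface $f=0$ over $\mathbb{F}_p$ at the origin.
Albert $R$-algebras correspond to torsors under the split group of type $F_4$. So, whatever $f$ and $d$ are, an Albert $R$-algebra that splits over $K$ is already split.
If $d\leq 6$, the same holds for forms of the Chevalley group of type $E_8$.
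\end{mainex}

\end{document}
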